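\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathbb D}}
\renewcommand{\O}{{\mathscr O}}
\newcommand{\git}{/\!\!/}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The Oka principle for arbitrary reductive group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let a reductive complex Lie group $G$, with maximal compact subgroup $K$, act on a reduced Stein space $X$ and a complex manifold $Y$. We prove that if $Y^H$ is Oka for the stabiliser $H$ of every closed orbit in $X$, then every continuous $K$-map $X\to Y$ can be deformed to a holomorphic $G$-map, with parameters, approximation, and jet interpolation. The hypothesis is sharp. This settles a conjecture of Kutzschebauch, L\'arusson, and Schwarz, previously known for $G$-elliptic targets and for special classes of sources. The theorem extends to sections of equivariant submersions. It follows that the $G$-Oka and $G$-Runge properties are equivalent and that every Stein $G$-Oka manifold is $G$-elliptic.
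\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

\noindent
A complex manifold is Oka when the holomorphic maps into it from Stein spaces are governed by topology alone. Every continuous map can then be deformed to a holomorphic one, and the deformation can be made to approximate, to interpolate, and to depend on parameters. Grauert proved such results for homogeneous targets, Gromov \cite{Gromov1989} for elliptic targets, and Forstneri\v c for all targets with the convex approximation property. Our reference for this theory is \cite{Forstneric2017}.

Actions of a reductive complex Lie group $G$ were brought into Grauert's theory by Heinzner and Kutzschebauch \cite{HK1995}, and Kutzschebauch, L\'arusson, and Schwarz went on to treat bundles of homogeneous spaces \cite{KLS2018}. In \cite{KLS2021}, the latter authors defined a $G$-manifold $Y$ to be \emph{$G$-Oka} if the fixed-point manifold $Y^H$ is Oka for each reductive closed subgroup $H$ of $G$. They conjectured that this condition suffices for the equivariant Oka principle with approximation, jet interpolation, and parameters. They proved the case without parameters for Stein manifold sources with finite stabilisers, and the case without parameters, approximation, or interpolation for sources with a single slice type.

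The strongest subsequent result that we know of is in \cite{KLS2025}. There the source is an arbitrary reduced Stein $G$-space and parameters are allowed, but the target must be $G$-elliptic, that is, it must carry a dominating equivariant spray. This is strictly more than being $G$-Oka (Example \ref{e:nonelliptic}). Even for Stein targets with an action of $\C^*$, it was left open whether the two conditions agree.

In this paper we prove the conjecture, under a hypothesis that involves only the stabilisers of closed orbits in the source. As in \cite{KLS2021}, a manifold is called Oka if each of its components is, so the empty manifold is Oka.

\begin{theorem*}
Let $G$ be a reductive complex Lie group with maximal compact subgroup $K$. Let $X$ be a reduced Stein $G$-space and $Y$ a complex $G$-manifold with a metric $d$. Suppose that $Y^H$ is Oka whenever $H$ is the stabiliser of a point of $X$ with closed orbit.

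Let $A\subset X$ be a $K$-invariant $\O(X)$-convex compact set, $Z\subset X$ a $G$-invariant subvariety, and $P_0\subset P$ compact subsets of $\R^m$. Let $f:P\times X\to Y$ be a continuous family of $K$-equivariant maps $f_p$ that are holomorphic on a fixed neighbourhood of $A$, on $Z$, and, for $p\in P_0$, on $X$. Then for every $\epsilon>0$ there is a homotopy $f^t$, $t\in[0,1]$, of continuous families of $K$-equivariant maps, with $f^0=f$, such that:
\begin{enumerate}
\item $f^1_p$ is holomorphic and $G$-equivariant for every $p\in P$;
\item $f^t=f$ on $(P\times Z)\cup(P_0\times X)$;
\item the maps $f^t_p$ are holomorphic on a fixed neighbourhood of $A$, and $d(f^t,f)<\epsilon$ on $P\times A$.
\end{enumerate}
If the maps $f_p$ are holomorphic on a fixed neighbourhood of $Z$ and $\ell\geq0$ is an integer, then we can also arrange that:
\begin{enumerate}
\item[(4)] the maps $f^t_p$ are holomorphic on a fixed neighbourhood of $Z$ and agree with $f_p$ to order $\ell$ along $Z$.
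\end{enumerate}
\end{theorem*}

Taking $P$ to be a ball and $P_0$ its boundary, we see that the inclusion of the space of holomorphic $G$-maps $X\to Y$ into the space of continuous $K$-maps is a weak homotopy equivalence. For a given collection of stabilisers, the hypothesis is also necessary (Corollary \ref{c:sharp}). We in fact prove the theorem for sections of equivariant submersions (Theorem \ref{t:sections}).

The difficulty lies in the orbits that are not closed, and two observations overcome it. First, the only $G$-invariant neighbourhood of the union of the closed orbits is $X$ itself. When the closed orbits have a single type, the problem can therefore be solved on their union by the ordinary Oka principle, and a merely local extension of the solution is automatically global. Second, covariants form a coherent sheaf on $X\git G$, so the small deformations of a $G$-map are described by finitely many invariant functions. We thus need only sprays on whose parameters $G$ acts trivially. They create no new stabilisers, and they can be glued on the quotient by a Laurent decomposition.

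Sections \ref{s:Stein} and \ref{s:sections} contain preparations. In Section \ref{s:approximation}, we prove the Oka principle with approximation. Induction over strata is used there, as it is in \cite{KLS2021}, and the gluing of sprays is the method of Gromov and Forstneri\v c. In Section \ref{s:parameters}, we add parameters and interpolation. To get interpolation from approximation we adapt an argument of Kusakabe \cite{Kusakabe2020b}, and to get jet interpolation we adapt one of L\'arusson \cite{Larusson2005} (see also \cite[Section 5]{Forstneric2005}). We also rely on Heinzner's orbit convexity \cite{Heinzner1991} and on the Stein neighbourhoods of Forstneri\v c and Wold \cite{FW2010}.

In Section \ref{s:consequences}, we show that the $G$-Oka property is equivalent to the $G$-Runge property, as conjectured in \cite{KLS2021}, and to Kusakabe's condition $G$-$\mathrm{Ell}_1$. We deduce that a Stein $G$-Oka manifold is $G$-elliptic. This answers two questions from \cite{KLS2025}; in particular, the Koras--Russell cubic is $\C^*$-elliptic.

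\section{Equivariant Stein theory}  \label{s:Stein}

\noindent
Complex spaces are taken to be reduced, second countable, and finite-dimensional. Subvarieties are closed unless we say otherwise, and actions of $G$ are holomorphic. We fix a Stein $G$-space $X$ with categorical quotient $\pi:X\to Q=X\git G$, and write $X_B=\pi^{-1}(B)$ for $B\subset Q$.

For brevity, a compact subset of a Stein space is called \emph{convex} if it is holomorphically convex and, when $K$ acts, $K$-invariant. If $A\subset A'$ are convex and $Z$ is an invariant subvariety, then $A\cup(Z\cap A')$ is convex. By the identity theorem, a holomorphic $K$-map between $G$-spaces is a $G$-map.

A continuous linear surjection of Fr\'echet spaces is open, so null sequences lift to null sequences. It has a continuous right inverse \cite{Michael1956}, and by nuclearity, holomorphic maps from a polydisc lift through it.

We use the following standard facts; see \cite{Snow1982, Heinzner1991, HK1995, HH1999}.

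\smallskip\noindent
\textbf{Quotients.} The space $Q$ is Stein, with structure sheaf $(\pi_*\O_X)^G$. Each fibre of $\pi$ contains a unique closed orbit, which lies in the closure of every orbit in the fibre. Closed $G$-invariant sets have closed images, and a $G$-invariant subvariety $Z$ maps onto the subvariety $\pi(Z)=Z\git G$.

\smallskip\noindent
\textbf{Strata.} The \emph{type} of $q\in Q$ is the conjugacy class $(H)$ of the stabilisers on the closed orbit over $q$. These are reductive. The sets $Q_{(H)}$ of points of each type form a locally finite partition of $Q$ into locally closed subvarieties. The points whose stabiliser contains a conjugate of a given $H$ form a subvariety.

The union $X_{(H)}$ of the closed orbits over $Q_{(H)}$ is a subvariety of $\pi^{-1}(Q_{(H)})$. Locally on $Q_{(H)}$, there are holomorphic sections $\sigma:U\to X^H$ of $\pi$ such that
\begin{equation} \label{eq:slice}
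G/H\times U\to X_{(H)}\cap X_U,\qquad (gH,q)\mapsto g\sigma(q),
\end{equation}
is biholomorphic. Indeed, by the slice theorem $X$ is locally of the form $G\times^HS$, and $\sigma$ is the inverse of the embedding $S^H\to S\git H$.

\smallskip\noindent
\textbf{Covariants.} For a $G$-module $V$, the sheaf $U\mapsto\O^G(X_U,V)$ on $Q$ is coherent \cite{Roberts1986}. Over a relatively compact open set $Q'$ it is therefore generated by a finite tuple $u=(u_1,\dots,u_n)$ in $\O^G(X,V)$. We say that $u$ \emph{generates over} $Q'$. For every Stein open $U\subset Q'$, the map
\[ \O(U)^n\to\O^G(X_U,V),\qquad \eta\mapsto u\eta=\sum(\eta_i\circ\pi)u_i, \]
is then surjective. Lifting holomorphic maps from polydiscs shows that $u$ also generates over $Q'\times\C^k$ for the space $X\times\C^k$. Here and below, $G$ acts trivially on such extra factors.

\smallskip\noindent
\textbf{Kempf--Ness sets.} By a \emph{Kempf--Ness set} we mean a closed $K$-invariant set $R\subset X$ such that $\pi\vert R$ is proper, $R$ meets each fibre of $\pi$ in a single $K$-orbit contained in the closed $G$-orbit, and $G_x=(K_x)_\C$ for $x\in R$. If $\rho$ is a smooth $K$-invariant strictly plurisubharmonic exhaustion of $X$, then the minimum points of $\rho$ on the fibres of $\pi$ form such a set.

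\smallskip

We write $R_B=R\cap X_B$. A Kempf--Ness set induces one on $X_U$ for $U$ Stein and open, on each invariant subvariety, and on the product of $X$ with a Stein space. A convex compact set $A$ is \emph{full} if $R_{\pi(A)}\subset A$. If $B\subset Q$ is convex and $M\subset X_B$ is compact, then the hull of $KM\cup R_B$ is a full convex set with image $B$.

Say that $X$ has \emph{depth at most $k$} if there are $h_1,\dots,h_k\in\O(Q)$ without common zeros such that the type is constant on each of the sets $\{h_1=\dots=h_{i-1}=0,\ h_i\neq0\}$. Only the empty space has depth $0$.

\begin{lemma} \label{l:depth}
If $U\subset Q$ is Stein, open, and relatively compact, then $X_U$ has finite depth.
\end{lemma}

\begin{proof}
List the types that occur in $U$ as $(H_1),\dots,(H_l)$, with smaller groups first. The set $Q^i$ of points in $U$ of type $(H_j)$ with $j\geq i$ is the trace of a subvariety of $Q$. It is therefore the zero set in $U$ of finitely many functions in $\O(Q)$. Take such functions for $Q^2$, then those for $Q^3$, and so on up to $Q^l$, and end with the constant $1$.
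\end{proof}

If $\tau$ is a continuous $K$-invariant plurisubharmonic function on $X$, $x\in X$, and $\xi\in\mathfrak k$, then $\tau(\exp(z\xi)x)$ is subharmonic in $z$ and independent of $\Re z$. Hence
\begin{equation} \label{eq:convex}
t\mapsto\tau(\exp(it\xi)x)\ \text{ is a convex function on }\R.
\end{equation}
This underlies the next two lemmas, the first of which is essentially due to Heinzner \cite{Heinzner1991}.

\begin{lemma} \label{l:saturate}
Let $A\subset X$ be convex and compact and $Z$ a $G$-invariant subvariety.
\begin{enumerate}
\item $\pi(A)$ is convex.
\item If $O$ is a neighbourhood of $A\cup Z$, then $GO\supset X_U$ for some neighbourhood $U$ of $\pi(A)\cup\pi(Z)$.
\item $A\cup Z$ has a basis of $K$-invariant Stein neighbourhoods $O$ such that every holomorphic $K$-map $f$ from $O$ to a $G$-space extends to a holomorphic $G$-map on $GO$, by the formula $f(gx)=gf(x)$.
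\end{enumerate}
\end{lemma}

The formula in (3) preserves locally uniform convergence, as well as continuous or holomorphic dependence on parameters.

\begin{proof}
If an invariant subvariety $F$ misses $A$, then some holomorphic function equals $1$ on $F$ and has modulus less than $\frac12$ on $A$. Averaging over $K$ makes it invariant. Taking $F$ to be a fibre of $\pi$, we get (1). Taking $F$ to be a closed orbit, we see that $A$ meets every closed orbit over $\pi(A)$. The same holds for $Z$. So if $O$ is open, the closed set $\pi(X\setminus GO)$ misses $\pi(A)\cup\pi(Z)$, which gives (2).

For (3), let $N$ be a $K$-invariant open neighbourhood of $A\cup Z$. Exhaust $X$ by convex sets $A=A_0\subset A_1\subset\cdots$, and cover $X\setminus N$ by compact sets $C_j$ disjoint from $A_j\cup Z$. There is a finite sum $\tau_j$ of squared moduli of holomorphic functions vanishing on $Z$, with $\tau_j<2^{-j-1}$ on $A_j$ and $\tau_j>1$ on $C_j$. Let $\tau$ be the average of $\sum\tau_j$ over $K$. Then $O=\{\tau<1\}$ is Stein and $A\cup Z\subset O\subset N$.

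Suppose that $x,gx\in O$, and write $g=k\exp(i\xi)$ with $k\in K$ and $\xi\in\mathfrak k$. By \eqref{eq:convex}, $\exp(z\xi)x\in O$ for $0\leq\Im z\leq1$. The identity $f(\exp(z\xi)x)=\exp(z\xi)f(x)$ holds for real $z$, hence on this strip. Thus $f(gx)=gf(x)$, and the extension is well defined.
\end{proof}

The usual retraction onto a Kempf--Ness set does not lift to the total space of a submersion. The following substitute does, because it is given by group elements.

\begin{lemma} \label{l:push}
Let $R$ be the Kempf--Ness set of $\rho$ and $N$ a neighbourhood of $R$. There is a continuous $K$-map $\xi:X\to\mathfrak k$ such that $g_t(x)=\exp(it\xi(x))$ satisfies
\[ g_1(x)x\in N \quad\text{and}\quad \rho(g_t(x)x)\leq\rho(x)\qquad\text{for all } x\in X,\ t\in[0,1]. \]
\end{lemma}

\begin{proof}
Fix an invariant inner product on $\mathfrak k$. The map $\xi\mapsto K\exp(i\xi)$ identifies $\mathfrak k$ with the symmetric space $K\backslash G$, which is complete, simply connected, and nonpositively curved. Its geodesics are the curves $t\mapsto K\exp(it\xi)g$, and $|\xi|$ is the distance from the base point. By \eqref{eq:convex}, for $x\in X$ and $\delta>0$, the function
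\[ K\exp(i\xi)\mapsto\rho(\exp(i\xi)x)+\delta|\xi|^2 \]
is proper and strictly convex along geodesics. It has a unique minimum point $\xi_\delta(x)$, and $\delta|\xi_\delta(x)|^2\leq\rho(x)-\min\rho$. Uniqueness and this bound show that $\xi_\delta(x)$ is continuous in $(\delta,x)$ and equivariant in $x$. Comparison with $\xi=0$, together with \eqref{eq:convex}, gives $\rho(\exp(it\xi_\delta(x))x)\leq\rho(x)$ for $t\in[0,1]$.

Let $(x_j,\delta_j)\to(x,0)$ and $y_j=\exp(i\xi_{\delta_j}(x_j))x_j$. Since $\rho(y_j)\leq\rho(x_j)$, the sequence $(y_j)$ is relatively compact. A limit point $y$ lies in the fibre of $x$, and minimality gives $\rho(y)\leq\rho(gx)$ for all $g\in G$. As $\overline{Gx}$ meets $R$, it follows that $y\in R$. Hence $\exp(i\xi_\delta(x))x\in N$ for all small $\delta$, locally uniformly in $x$. Set $\xi(x)=\xi_{\delta(x)}(x)$ for a sufficiently small positive $K$-invariant continuous function $\delta(x)$.
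\end{proof}

Now let $P_0\subset P\subset\R^m$ be compact, let $Z$ be a $G$-invariant subvariety, and put
\[ \Sigma=(P\times Z)\cup(P_0\times X). \]
For a $K$-invariant open set $O\subset X$, a \emph{holomorphic family} on $(P\times O)\cup\Sigma$ is a $K$-map $f$, continuous on $P\times O$ and on $\Sigma$, such that $f_p=f(p,\cdot)$ is holomorphic on $O$, on $Z$, and, if $p\in P_0$, on $X$. We need the parametric Cartan--Oka--Weil theorem in the following form (compare \cite[Theorem 2.8.4]{Forstneric2017}).

\begin{lemma} \label{l:COW}
Let $X'\subset X$ be a $K$-invariant Stein open set, and let $O\subset X'$ be a neighbourhood of a convex compact set $A$. Let $w$ be a holomorphic family on $(P\times O)\cup(\Sigma\cap(P\times X'))$ with values in a $G$-module. Then $w$ can be uniformly approximated on $P\times A$ by holomorphic families on $P\times X'$ that equal $w$ on $\Sigma$.
\end{lemma}

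\begin{proof}
We can average at the end, so we ignore the action. Subtract from $w_p$ an extension of $w_p\vert Z$ to $X'$ that is continuous in $p$. Then $w_p$ vanishes on $Z$. Let $\mathscr F$ be the Fr\'echet space of holomorphic maps on $X'$ that vanish on $Z$. Extend $w:P_0\to\mathscr F$ to $P$ by Dugundji's theorem, and subtract again. Now $w$ vanishes on $\Sigma$. Each $w_p$ can be approximated on $A$ by an element of $\mathscr F$, which we take to be $0$ if $p\in P_0$. Combine these elements by a fine partition of unity on $P$, in which the functions attached to points outside $P_0$ vanish on $P_0$.
\end{proof}

\section{Equivariant sections of submersions}  \label{s:sections}

\noindent
From now on, $\varpi:E\to X$ is a $G$-equivariant holomorphic submersion of complex spaces, and $d$ is a complete metric on $E$. The main example is $E=X\times Y$. We denote the pullback of $E$ to another space by the same letter.

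Let $T$ be a second countable, locally compact Hausdorff $K$-space with a given $K$-map to $X$. A \emph{section on $T$} is a continuous $K$-equivariant lifting $T\to E$, and a homotopy always consists of such sections. A homotopy $\phi^t$ is \emph{$\epsilon$-small on $C$} if $d(\phi^t,\phi^0)<\epsilon$ on $C$ for all $t$. A holomorphic section \emph{over} an open set $U\subset Q$ is one on $X_U$. It is $G$-equivariant.

Two sections $\sigma$ as in \eqref{eq:slice} differ by a holomorphic map into $N_G(H)/H$. The spaces $\sigma^*(E^H)$ therefore glue to a complex space $E_{(H)}$ over $Q_{(H)}$. Its continuous, respectively holomorphic, sections correspond to the continuous, respectively holomorphic, $G$-equivariant sections of $E$ on $X_{(H)}$.

A holomorphic map $E'\to Q'$ has the \emph{basic Oka property} if the following holds for every holomorphic map from a Stein space $T$ to $Q'$ and every convex compact $B\subset T$: each continuous lifting $T\to E'$ that is holomorphic near $B$ can be deformed to a holomorphic lifting, through liftings that are arbitrarily close to it on $B$. By Forstneri\v c's theorem \cite[Theorem 5.4.4]{Forstneric2017}, holomorphic fibre bundles with Oka fibres have this property. (If the fibres are disconnected, one restricts to the components met by the lifting.) So do elliptic submersions \cite[Theorem 6.2.2]{Forstneric2017}.

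We say that $E$ is \emph{Oka along the closed orbits} if each of the maps $E_{(H)}\to Q_{(H)}$ has the basic Oka property. This condition passes to $X_U$ for $U$ Stein and open, to invariant subvarieties of $X$, and to products of $X$ with Stein spaces. If $E=X\times Y$, then $E_{(H)}$ is a fibre bundle with fibre $Y^H$, so the condition holds under the hypothesis of the Main Theorem. It is not needed in the present section.

\begin{lemma} \label{l:chart}
Let $C\subset E$ be compact and $K$-invariant. There are a $G$-module $V$, $K$-invariant open sets $W\supset C$ in $E$ and $\Omega$ in $X\times V$, and continuous $K$-maps $\iota:W\to V$ and $r:\Omega\to W$ such that
\[ \varpi(r(x,v))=x,\qquad r(\varpi(e),\iota(e))=e. \]
If $C$ has a Stein neighbourhood, then $\iota$ and $r$ can be taken to be holomorphic. In that case there is also a holomorphic $K$-map $\Lambda$ into $V$, defined on a neighbourhood of $\{(v,r(x,v)):(x,v)\in\Omega\}$ in $V\times W$, such that
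\[ \Lambda(v,r(x,v))=v,\qquad r(\varpi(e),\Lambda(v,e))=e. \]
\end{lemma}

We call these data a \emph{chart} at $C$, or a \emph{holomorphic chart} in the second case.

\begin{proof}
Suppose that $W_0$ is a Stein neighbourhood of $C$. The open set $W_1=\bigcap_{k\in K}kW_0$ is Stein, since the hull in $W_1$ of a compact set lies in the intersection of its hulls in the sets $kW_0$. Replace $C$ by its hull in $W_1$.

Let $T^v\!E$ be the vertical tangent bundle. The $K$-finite functions are dense in $\O(W_1)$. By compactness, finitely many of them give a holomorphic $K$-map $\iota:W_1\to V$ such that $d\iota$ is injective on $T^v\!E\vert C$ and $(\varpi,\iota)$ is injective on $C$. Shrink $W_1$ so that $d\iota:T^v\!E\to W_1\times V$ is injective throughout. By Theorem B it has a holomorphic left inverse, which we average over $K$. The kernel $\nu$ of the result is an invariant holomorphic complement to $d\iota(T^v\!E)$. Let $\Pi(e):V\to\nu_e$ be the associated projection.

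By the inverse function theorem with parameters, the map
\[ \Theta:\nu\to X\times V,\qquad (e,v)\mapsto(\varpi(e),\iota(e)+v), \]
is a local isomorphism along the zero section. It is injective on the zero section over $C$, so it is an open embedding on an invariant neighbourhood $\nu'$ of that compact set. Let $W=\{e:(e,0)\in\nu'\}$ and replace $\nu'$ by its part over $W$. Let $\Omega=\Theta(\nu')$, and let $r$ be $\Theta^{-1}$ followed by the bundle projection. Put
\[ \Lambda(v,e)=\iota(e)+\Pi(e)(v-\iota(e))\quad\text{whenever}\quad \big(e,\Pi(e)(v-\iota(e))\big)\in\nu'. \]
The identities are immediate. Without a Stein neighbourhood, we construct $\iota$ and $r$ in the same way from smooth $K$-finite functions, taking $\nu$ to be the real orthogonal complement.
\end{proof}

\begin{lemma} \label{l:homotopy}
Let $T'$ denote a closed invariant subset of $T$.
\begin{enumerate}
\item A section on $T'$ extends to a neighbourhood of $T'$. If $\phi$ is a section on $T$, then every homotopy of $\phi\vert T'$ extends to a homotopy of $\phi$.
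\item Let $\phi$ be a section on $T$, $C\subset T$ an invariant compact set, and $\epsilon>0$. There is $\delta\in(0,\epsilon)$, independent of $T'$, with the following property. Let $\psi$ be a section on $T'\cup C$ with $d(\psi,\phi)<\delta$ on $C$. Suppose that $\phi\vert T'$ is joined to $\psi\vert T'$ by a homotopy that is $\delta$-small on $T'\cap C$. Then $\phi$ is joined to $\psi$ on $T'\cup C$ by a homotopy that is $\epsilon$-small on $C$ and constant at each point of $C$ where $\psi=\phi$. The same $\delta$ works for all invariant compact subsets of $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $T'$ is compact, take a chart at the image of the section, extend its composition with $\iota$ by Tietze's theorem, average, and apply $r$. In general, exhaust $T$ by invariant compact sets $T_j$, each in the interior of the next. Suppose that the section has been extended to $T'\cup N_j$, where $N_j\subset T_{j+1}$ is compact and invariant. Extend it from $N_j\cup(T'\cap T_{j+2})$ to a neighbourhood, and restrict to an invariant compact neighbourhood $N_{j+1}\subset T_{j+2}$ of $N_j\cup(T'\cap T_{j+1})$. By induction we obtain an extension to $\bigcup N_j$. To extend a homotopy, apply this to $(T\times\{0\})\cup(T'\times[0,1])$ and multiply the time variable by an invariant cut-off function.

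(2) Take a chart at $\phi(C)$. For small $\delta$, the following holds at every point $x$ of some neighbourhood of $C$. If points in the fibre of $\phi(x)$ are within $\delta$ of $\phi(x)$, then $r$ is defined on the convex hull of their images under $\iota$, and takes values within $\epsilon$ of $\phi(x)$ there.

Let $\phi^t$ be the given homotopy. Choose an invariant continuous function $\chi:T'\cup C\to[0,1]$, equal to $1$ on $C$, whose support lies in that neighbourhood and meets $T'$ only where $\phi^t$ is $\delta$-small. The required homotopy is
\[ r\big(\,\cdot\,,\ \chi\,((1-t)\iota\phi+t\,\iota\psi)+(1-\chi)\,\iota\phi^t\big) \]
on the support of $\chi$, and $\phi^t$ elsewhere.
\end{proof}

The next lemma provides holomorphic charts for families, with the parameter regarded as a complex variable. Part (1) is a variant of the main result of \cite{FW2010}.

\begin{lemma} \label{l:family}
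Let $A\subset A'$ be convex compact subsets of $X$. Let $f$ be a holomorphic family of sections on $(P\times O)\cup\Sigma$, where $O$ is a neighbourhood of $A$. Put
\[ D=(P\times A)\cup(\Sigma\cap(P\times A'))\subset\C^m\times X, \]
and view $f$ as a section of $\C^m\times E\to\C^m\times X$.
\begin{enumerate}
\item $D$ is convex, and $f(D)$ has a Stein neighbourhood in $\C^m\times E$.
\item Given a holomorphic chart at $f(D)$ and $\epsilon>0$, there is a holomorphic family $w:P\times O'\to V$, where $O'$ is a neighbourhood of $A'$, such that $r(p,x,w_p(x))$ is defined near $D$, equals $f$ on $\Sigma\cap(P\times O')$, and is within $\epsilon$ of $f$ on $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $p\in P$, the slice $D_p$ is $A'$ or $A\cup(Z\cap A')$, so it is convex. A point $(p,x)$ in the hull of $D$ has $p\in P$. Testing with the functions $b(x)\exp(-j\sum(\zeta_i-p_i)^2)$, where $b\in\O(X)$ and $j\to\infty$, gives $x\in D_p$. So $D$ is convex.

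Let $\Gamma=f(D)\subset\R^m\times E$. The slice $\Gamma_p$ is convex in every Stein open set $W\subset E$ that contains it. Indeed, a point $e$ in its hull lies over some $x\in D_p$. For $b\in\O(W)$, the function $b\circ f_p$ is a uniform limit on $D_p$ of elements of $\O(X)$, by Lemma \ref{l:COW} for the trivial group and the Oka--Weil theorem. Hence $b(e)=b(f_p(x))$ for all $b$, so $e=f_p(x)$.

Such a set $W$ exists. By Siu's theorem \cite{Siu1976}, the image of a holomorphic section on a Stein open set has a Stein neighbourhood. This settles the case $p\in P_0$, and shows that $f_p(A)$ is convex in a Stein open set. Now we use \cite[Theorem 2.1]{Forstneric2005}: if $S$ is a Stein subvariety of a complex space, $C$ is a compact set that is convex in some Stein neighbourhood, and $C\cap S$ is convex in $S$, then $C\cup S$ has a Stein neighbourhood. We take $C=f_p(A)$ and $S=f_p(Z)$.

Since $\Gamma$ is compact, there are finitely many closed balls $B_i\subset\R^m$, whose interiors cover $P$, and Stein open sets $W_i\subset E$ with $\Gamma_p\subset W_i$ for $p\in B_i$. Choose a relatively compact open neighbourhood $N$ of $\Gamma$ in $\R^m\times E$ such that $\overline N$ lies over the union of these interiors and $(\overline N)_p\subset W_i$ for $p\in B_i$.

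If $p$ is an interior point of $B_i$, there is a smooth strictly plurisubharmonic function on $W_i$ that is negative on $\Gamma_p$ and positive on $(\partial N)_p$. These inequalities persist for nearby $p$. A smooth partition of unity in $p$ thus gives a smooth function $\psi$ near $\overline N$, strictly plurisubharmonic in the second variable, negative on $\Gamma$, and positive on $\partial N$. For large $c$, the function
\[ \Psi(\zeta,e)=\psi(\Re\zeta,e)+c\,|\Im\zeta|^2 \]
is strictly plurisubharmonic where $(\Re\zeta,e)\in N$. The subset where $\Psi<0$ contains $\Gamma$ and is exhausted by $-1/\Psi$. It is Stein by Narasimhan's theorem \cite{Narasimhan1962}.

(2) Choose a $K$-invariant Stein neighbourhood $O'$ of $A'$ so small that $f$ maps $\Sigma\cap(P\times O')$ into the domain of $\iota$. Apply Lemma \ref{l:COW} to $\iota\circ f$.
\end{proof}

\begin{lemma} \label{l:extend}
Let $f$ be a holomorphic section over a neighbourhood $U$ of a convex compact set $B\subset Q$. Let $f_j$ be holomorphic sections on an invariant subvariety $Z$ that converge to $f$ locally uniformly on $Z\cap X_U$. Let $M\subset X_B$ and $L\subset Q$ be compact and let $\epsilon>0$. For all large $j$, there is a holomorphic section $f'$ over a neighbourhood of $B\cup(L\cap\pi(Z))$ that agrees with $f_j$ on $Z$ and satisfies $d(f',f)<\epsilon$ on $M$.
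\end{lemma}

\begin{proof}
Take a full convex set $A\supset M$ with image $B$, and a holomorphic chart at $f(A)$. Let $O\Subset X_U$ be a $K$-invariant Stein neighbourhood of $A$ with $f(\overline O)\subset W$. For large $j$, the maps $\iota f_j-\iota f$ are defined on $Z\cap O$, and they tend to $0$. By Theorem B, the open mapping theorem, and averaging, they extend to holomorphic $K$-maps $v_j:O\to V$ that tend to $0$ locally uniformly. For large $j$, the section $r(\cdot,\iota f+v_j)$ is defined near $A$, equals $f_j$ on $Z$, and is within $\epsilon/2$ of $f$ on $A$.

Apply Lemma \ref{l:family}, with $P$ a point and $P_0$ empty, to this section near $A$ together with $f_j$ on $Z$. Take $A'$ to contain $A\cup R_L$. We get a holomorphic section near the convex set $A\cup(Z\cap A')$, equal to $f_j$ on $Z$ and within $\epsilon$ of $f$ on $A$. Lemma \ref{l:saturate} extends it over a neighbourhood of $B\cup(L\cap\pi(Z))$. By $G$-equivariance, the extension still agrees with $f_j$ on $Z$.
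\end{proof}

\section{Equivariant Oka principle with approximation}  \label{s:approximation}

\noindent
In this section and the next, $E$ is Oka along the closed orbits and $R$ is a Kempf--Ness set in $X$. Until the last step of the proof of the Main Theorem, we keep track of homotopies only on $R$.

\begin{theorem} \label{t:basic}
Let $f$ be a holomorphic section over a neighbourhood of a convex compact set $B\subset Q$, and let $\phi$ be a section on $R$ with $\phi=f$ on $R_B$. Then there are a neighbourhood $U$ of $B$ and holomorphic sections $f_j$ on $X$, converging to $f$ locally uniformly on $X_U$, such that $\phi$ is joined to $f_j\vert R$ by a homotopy that is $1/j$-small on $R_B$.
\end{theorem}

Note that \emph{$B$ can always be enlarged}. If $B^+$ is a sufficiently small convex compact neighbourhood of $B$, then $\phi$ is close to $f$ on $R_{B^+}$. By Lemma \ref{l:homotopy}, $\phi$ can then be deformed, by a homotopy that is constant on $R_B$, to a section that equals $f$ on $R_{B^+}$.

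We prove the theorem after three lemmas.

\begin{lemma} \label{l:exhaust}
Theorem \ref{t:basic} holds for $X$ if the following is true for all $B$, $f$, and $\phi$ as in the theorem.
\begin{itemize}
\item[$(*)$] For every convex compact $L\supset B$, compact $M\subset X_B$, and $\epsilon>0$, there are a holomorphic section $f'$ over a neighbourhood of $L$, with $d(f',f)<\epsilon$ on $M$, and a homotopy on $R_L$ from $\phi$ to $f'$ that is $\epsilon$-small on $R_B$.
\end{itemize}
\end{lemma}

\begin{proof}
Enlarge $B$ to $L_0=B^+$, and let $U$ be the interior of $L_0$. Given a compact set $M_0\subset X_{L_0}$ and $\epsilon>0$, exhaust $Q$ by convex compact sets $L_0\subset L_1\subset\cdots$ and $X$ by compact sets $M_0\subset M_1\subset\cdots$, with $M_i\subset X_{L_i}$. Apply $(*)$ successively to $L_i\subset L_{i+1}$, $M_i$, and $2^{-i-1}\epsilon$, each time extending the homotopy to $R$ by Lemma \ref{l:homotopy}. The sections converge locally uniformly to a holomorphic section on $X$, within $\epsilon$ of $f$ on $M_0$. The concatenated homotopies converge to a homotopy that ends at this section and is $\epsilon$-small on $R_B$. Now let $M_0$ exhaust $X_U$ and let $\epsilon\to0$.
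\end{proof}

\begin{lemma} \label{l:one-type}
Theorem \ref{t:basic} holds if all points of $Q$ have the same type $(H)$.
\end{lemma}

\begin{proof}
Here $X_{(H)}$ is a subvariety of $X$ that contains $R$ and maps onto $Q$. For $x\in R$, the point $\phi(x)$ is fixed by $K_x$, and hence by $G_x=(K_x)_\C$. So $\phi(gx)=g\phi(x)$ extends $\phi$ to a $G$-equivariant section on $X_{(H)}$.

This extension is continuous. Indeed, let $q_j\to q$ in the setting of \eqref{eq:slice}. Since $\pi\vert R$ is proper, after passing to a subsequence there are $g_j\to g$ in $G$ with $g_j\sigma(q_j)\in R$. Then $\phi(\sigma(q_j))=g_j^{-1}\phi(g_j\sigma(q_j))$ tends to $\phi(\sigma(q))$.

Thus $\phi$ defines a continuous section of $E_{(H)}\to Q$. After enlarging $B$ twice, this section is holomorphic near a convex compact neighbourhood $B^+$ of the original $B$. The basic Oka property gives holomorphic sections $f_j$ of $E$ on $X_{(H)}$ that converge to $f$ locally uniformly over $B^+$. It also gives homotopies on $R$ from $\phi$ to $f_j$ that become arbitrarily small on $R_B$.

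Apply Lemma \ref{l:extend} with $Z=X_{(H)}$. Since $\pi(Z)=Q$, the resulting section $f'$ is defined over a neighbourhood of $L$. It equals $f_j$ on $R_L$, so $(*)$ holds.
\end{proof}

The third lemma replaces a local spray by a spray that is defined on all of $X$ and entire in its parameter. The two differ only by an invariant change of the parameter.

\begin{lemma} \label{l:spray}
Suppose that Theorem \ref{t:basic} holds for $X\times\C^n$. Fix a holomorphic chart. Let $A\subset X$ be a full convex compact set with image $B$, let $w$ be a holomorphic $K$-map from a neighbourhood of $A$ to $V$, and let $u=(u_1,\dots,u_n)$ generate over a neighbourhood of $B$. Let $\Delta\subset\C^n$ be a polydisc centred at $0$ such that
\[ s(x,z)=r(x,w(x)+u(x)z) \]
is defined on $A\times2\overline\Delta$. Extend $s$ over a neighbourhood of $B\times2\overline\Delta$ by Lemma \ref{l:saturate}. Let $\phi$ be a section on $R$ with $\phi=s(\cdot,0)$ on $R_B$ and $d(s(x,z),\phi(x))<\delta$ on $R_B\times2\overline\Delta$.

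Then there are a neighbourhood $U$ of $B$, holomorphic sections $F_j$ on $X\times\C^n$, and holomorphic maps $\kappa_j:U\times\Delta\to\Delta$ tending uniformly to $0$, such that:
\begin{enumerate}
\item $F_j(x,z)=s(x,z+\kappa_j(\pi(x),z))$ on $X_U\times\Delta$;
\item there is a homotopy $\Phi_j^t$ on $R\times\C^n$ from $(x,z)\mapsto\phi(x)$ to $F_j$ that is $\delta$-small on $R_B\times\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend the homotopy $s(x,tz)$ from $R_B\times2\overline\Delta$ to a homotopy of $(x,z)\mapsto\phi(x)$ on $R\times\C^n$. Apply Theorem \ref{t:basic} to its final section, to $s$, and to the convex set $B\times2\overline\Delta$. We get holomorphic sections $F_j$ on $X\times\C^n$ that converge to $s$ over a neighbourhood of $B\times2\overline\Delta$. For large $j$, the concatenated homotopies satisfy (2).

Choose a relatively compact neighbourhood $O$ of $A$ as in Lemma \ref{l:saturate}(3), so small that on $\overline O\times2\overline\Delta$ the formula for $s$ holds and $F_j\to s$ uniformly. For large $j$, the holomorphic $K$-map
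\[ v_j=\Lambda(w+uz,F_j)-(w+uz):O\times2\Delta\to V \]
is defined. By Lemma \ref{l:chart}, $v_j\to0$ uniformly and $r(x,w+uz+v_j)=F_j$. The maps $v_j$ extend to $GO\times2\Delta$ and tend to $0$ locally uniformly there.

Take a Stein neighbourhood $U_1$ of $B$, over which $u$ generates, with $X_{U_1}\subset GO$. By the open mapping theorem, $v_j=u\kappa_j$, where $\kappa_j\to0$ in $\O(U_1\times2\Delta)^n$. Let $U\Subset U_1$ be a neighbourhood of $B$. For large $j$, (1) holds on $(O\cap X_U)\times\Delta$. By $G$-equivariance, it holds on $X_U\times\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:basic}]
Statement $(*)$ involves only a neighbourhood of $L$. By Lemmas \ref{l:depth} and \ref{l:exhaust} and induction, it suffices to prove $(*)$ when $X$ has depth at most $k\geq1$, assuming the theorem for spaces of depth at most $k-1$.

Let $h=h_1$ be the first function in the definition of depth. Put $Q_0=\{h=0\}$ and $S=Q\setminus Q_0$. Then $X_{Q_0}$ has depth at most $k-1$, and the Stein space $S$ has at most one type. Replacing $Q$ by an analytic polyhedron around $L$, we may assume that $Q$ is a subvariety of $2\D$ and $L\subset\D$, where $\D$ is the unit polydisc in some $\C^N$. Put $L_1=Q\cap\overline\D$.

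\smallskip\noindent
\textbf{Claim 1.} There are a convex compact neighbourhood $B'$ of $B\cup(L_1\cap Q_0)$ and a holomorphic section $f'$ over a neighbourhood of $B'$, with $d(f',f)<\epsilon$ on $M$, such that $\phi$ can be deformed to a section that equals $f'$ on $R_{B'}$ by a homotopy that is $\epsilon$-small on $R_B$.

\smallskip\noindent
\textit{Proof of Claim 1.} Let $\delta$ be given by Lemma \ref{l:homotopy}(2) for $\phi$, $R_B$, and $\epsilon$. The induction hypothesis, applied to $X_{Q_0}$ and $B\cap Q_0$, gives holomorphic sections $f_j$ on $X_{Q_0}$. They converge to $f$ on $X_{Q_0}\cap X_U$ for some neighbourhood $U$ of $B$. For large $j$, the homotopy from $\phi$ to $f_j$ on $R_{Q_0}$ is $\delta$-small on $R_{B\cap Q_0}$.

By Lemma \ref{l:extend}, for large $j$ there is a holomorphic section $f'$ over a neighbourhood of the convex set $B_1=B\cup(L_1\cap Q_0)$ that equals $f_j$ over $Q_0$ and is within $\delta$ of $f$ on $M\cup R_B$. Lemma \ref{l:homotopy}(2), with $T'=R_{L_1\cap Q_0}$, joins $\phi$ to $f'$ on $R_{B_1}$ by a homotopy that is $\epsilon$-small on $R_B$. Extend this homotopy to $R$, and enlarge $B_1$ to $B'$. This proves the claim.

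\smallskip

Rename $f'$ as $f$ and the deformed section as $\phi$. The next claim gives $(*)$ with $2\epsilon$ in place of $\epsilon$.

\smallskip\noindent
\textbf{Claim 2.} There is a holomorphic section $f'$ over $Q\cap\D$, with $d(f',f)<\epsilon$ on $M$, that is joined to $\phi$ on $R_L$ by a homotopy that is $\epsilon$-small on $R_B$.

\smallskip\noindent
\textit{Proof of Claim 2.} Choose $c>0$ with $L_1\cap\{|h|\leq3c\}\subset B'$. Let $\delta$ be given by Lemma \ref{l:homotopy}(2) for $\phi$, $R_{B'}$, and $\epsilon$. Take a full convex set $A\supset M$ with image $B'$, a holomorphic chart at $f(A)$, and a tuple $u$ that generates over a neighbourhood of $B'$. For a small polydisc $\Delta$, the section
\[ s(x,z)=r(x,\iota f(x)+u(x)z) \]
is defined and within $\delta$ of $f(x)$ on $A\times2\overline\Delta$. Extend it over a neighbourhood of $B'\times2\overline\Delta$.

The set $A\cap\{|h\circ\pi|\geq c\}$ is full and convex in $X_S$, with image $C=B'\cap\{|h|\geq c\}$. By Lemma \ref{l:one-type}, we may apply Lemma \ref{l:spray} to it in the space $X_S$. We obtain sections $F_j$ on $X_S\times\C^n$, homotopies $\Phi_j^t$, and maps $\kappa_j$ on $U\times\Delta$, where $U$ is a neighbourhood of $C$.

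Embed $Q$ in $2\D\times\C$ as the graph of $h$, and denote the last coordinate by $\lambda$. Let $\Xi=\D\times\{c<|\lambda|<3c\}$. Since $Q\cap\overline\Xi\subset C$, there is a product $\Xi'\supset\overline\Xi$ of an open polydisc and an open annulus with $Q\cap\Xi'\subset U$. By Theorem B and the open mapping theorem, the maps $\kappa_j$ extend from $(Q\cap\Xi')\times\Delta$ to holomorphic maps $\Xi'\times\Delta\to\C^n$ that tend to $0$ locally uniformly. So $\kappa_j$ and $\partial\kappa_j/\partial z$ tend to $0$ uniformly on $\Xi\times\frac12\Delta$.

Let $\mathscr B$ be the Banach space of bounded holomorphic maps $\Xi\to\C^n$. The Laurent expansion in $\lambda$ decomposes $b\in\mathscr B$ as $b_+-b_-$. Here $b_+$ is holomorphic on $\D\times\{|\lambda|<3c\}$, $b_-$ is holomorphic on $\D\times\{|\lambda|>c\}$, and the linear maps $b\mapsto b_\pm$ are bounded in the supremum norm. Fix a closed ball about $0$ in $\mathscr B$ on which $b_\pm$ take values in $\frac12\Delta$. For large $j$, the map $b\mapsto\kappa_j(\cdot,b_-)$ is a contraction of this ball into itself. Its fixed point satisfies
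\[ b_+=b_-+\kappa_j(\cdot,b_-)\quad\text{on }\Xi. \]
By Lemma \ref{l:spray}(1), the formula
\[ f'(x)=\begin{cases} s(x,b_+(\pi(x))) & \text{if } |h(\pi(x))|<3c,\\ F_j(x,b_-(\pi(x))) & \text{if } |h(\pi(x))|>c, \end{cases} \]
defines a holomorphic section over $Q\cap\D$. At each point $x\in A$ over $Q\cap\D$, we have $f'(x)=s(x,z)$ for some $z\in2\Delta$. So $d(f',f)<\delta$ at these points, in particular on $M$ and on $R_{L\cap B'}$.

On $T'=R_{L\cap\{|h|\geq2c\}}$, the homotopy $\Phi_j^t(x,b_-(\pi(x)))$ joins $\phi$ to $f'$, and it is $\delta$-small on $T'\cap R_{B'}$. Since $R_L=T'\cup R_{L\cap B'}$, Lemma \ref{l:homotopy}(2) gives the required homotopy. This proves the claim and the theorem.
\end{proof}

\section{Equivariant Oka principle with parameters}  \label{s:parameters}

\noindent
We return to the set $\Sigma=(P\times Z)\cup(P_0\times X)$.

\begin{theorem} \label{t:interpolation}
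Let $f$ be a holomorphic family of sections on $\Sigma$, and let $\phi$ be a section on $P\times R$ that agrees with $f$ on $\Sigma\cap(P\times R)$. Then $f$ extends to a holomorphic family on $P\times X$ whose restriction to $P\times R$ is joined to $\phi$ by a homotopy that is constant on $\Sigma\cap(P\times R)$.
\end{theorem}

\begin{proof}
It suffices to prove the following claim. The homotopy in it extends to $P\times R$, remaining constant on $\Sigma$, so we can iterate as in the proof of Lemma \ref{l:exhaust}, starting from $B=\varnothing$.

\smallskip\noindent
\textbf{Claim.} Let $B\subset L$ be convex compact subsets of $Q$, let $M\subset X_B$ be compact, and let $\epsilon>0$. Suppose that $f$ has been extended as a holomorphic family over a neighbourhood of $B$, with $f=\phi$ on $P\times R_B$. Then there is a holomorphic family $f'$ over a neighbourhood of $L$ such that $f'=f$ on $\Sigma$ and $d(f',f)<\epsilon$ on $P\times M$. Moreover, $\phi$ is joined to $f'$ on $P\times R_L$ by a homotopy that is constant on $\Sigma$ and $\epsilon$-small on $P\times R_B$.

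\smallskip\noindent
\textit{Proof of the claim.} Let $L'$ be a convex compact neighbourhood of $L$. Take full convex sets $A\subset A'$ with images $B$ and $L'$, such that $M\subset A$, and define $D$ as in Lemma \ref{l:family}. It is full for the Kempf--Ness set $\C^m\times R$, and its image in $\C^m\times Q$ is
\[ D^\flat=(P\times B)\cup\big(P\times(\pi(Z)\cap L')\big)\cup(P_0\times L'). \]
We have $\phi=f$ on $C=D\cap(P\times R)$. Let $\delta$ be given by Lemma \ref{l:homotopy}(2) for $\phi$, $C$, and $\epsilon$. By the same lemma, there is $\delta'\in(0,\delta/4)$ such that every section on $C$ within $\delta'$ of $\phi$ is joined to $\phi$ by a $\delta/2$-small homotopy.

We first construct a local spray that is holomorphic in the parameter. Take a holomorphic chart at $f(D)$, and a family $w$ as in Lemma \ref{l:family}(2) with error less than $\delta'$. By Lemma \ref{l:saturate}, the germ of $w$ at $P\times A'$ extends over a relatively compact Stein neighbourhood $U_1$ of $L'$. Choose $u$ generating over $U_1$, and write $w_p=u\eta_p$, with $\eta_p\in\O(U_1)^n$ continuous in $p$. Choose a polydisc $\Delta$ so small that
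\[ r\big(p,x,u(x)(\eta_p(\pi(x))+z)\big) \]
is defined and within $\delta'$ of $f(p,x)$ for $(p,x)\in D$ and $z\in3\overline\Delta$.

Let $L''\subset U_1$ be a compact neighbourhood of $L'$. A partition of unity in $p$ and the Weierstrass theorem give $\tilde\eta\in\O(\C^m\times U_1)^n$ such that $\eta-\tilde\eta$ takes values in $\frac14\Delta$ on $P\times L''$. The section
\[ s(\zeta,x,z)=r\big(\zeta,x,u(x)(\tilde\eta(\zeta,\pi(x))+z)\big) \]
is holomorphic near $D\times2\overline\Delta$ and within $\delta'$ of $f$ on this set.

Next we make the spray global. Deform $\phi$, by a homotopy that is $\delta/2$-small on $C$, to a section $\phi'$ on $P\times R$ that equals $s(\cdot,0)$ on $C$. By Lemma \ref{l:homotopy}(1), $\phi'$ extends to $N\times R_{U_2}$, for Stein neighbourhoods $N$ of $P$ in $\C^m$ and $U_2\subset U_1$ of $L'$. By Theorem \ref{t:basic}, Lemma \ref{l:spray} applies to $D$, $s$, and $\phi'$ in the space $N\times X_{U_2}$, with $\delta/2$ in place of $\delta$. Let $F$, $\kappa$, and $\Phi^t$ be the objects that it provides, for a large index $j$.

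For $(p,q)$ in a neighbourhood of $D^\flat$ in $P\times Q$, the equation
\[ \gamma+\kappa(p,q,\gamma)=\eta_p(q)-\tilde\eta(p,q) \]
has a unique solution $\gamma=\gamma_p(q)$ in $\frac12\overline\Delta$, by the Cauchy estimates and the contraction principle. The solution is continuous, and holomorphic in $q$. By Lemma \ref{l:spray}(1),
\[ F(p,x,\gamma_p(\pi(x)))=r(p,x,w_p(x))\quad\text{near }D. \]
The left side therefore equals $f$ on $\Sigma$ near $D$. By $G$-equivariance, it equals $f$ on all of $\Sigma\cap(P\times X_{L'})$, since the orbit of each point of this set has a point of $C$ in its closure.

What remains is a linear problem on the quotient. Let $U'\subset L'$ be a Stein neighbourhood of $L$. By Lemma \ref{l:COW} for the trivial group, there is a holomorphic family $\gamma':P\times U'\to\C^n$ that equals $\gamma$ on $(P\times(\pi(Z)\cap U'))\cup(P_0\times U')$ and maps $P\times B$ into $\Delta$. Put
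\[ f'(p,x)=F(p,x,\gamma'_p(\pi(x))),\qquad (p,x)\in P\times X_{U'}. \]
Then $f'=f$ on $\Sigma$. At each point of $D$ over $U'$, $\gamma'$ lies in $\Delta$, so $f'(p,x)=s(p,x,z)$ for some $z\in2\Delta$. Hence $d(f',f)<\delta'$ at these points, in particular on $P\times M$.

The homotopy from $\phi$ to $\phi'$, followed by $\Phi^t(p,x,\gamma'_p(\pi(x)))$, joins $\phi$ to $f'$ on $T'=P\times R_L$. It is $\delta$-small on $C\cap T'$, a set that contains both $P\times R_B$ and $\Sigma\cap T'$. Lemma \ref{l:homotopy}(2) replaces it by a homotopy that is $\epsilon$-small on the former and constant on the latter.
\end{proof}

Here is the general form of our result. The Main Theorem is the case $E=X\times Y$.

\begin{theorem} \label{t:sections}
Let $X$ be a Stein $G$-space, and let $E\to X$ be a $G$-equivariant holomorphic submersion that is Oka along the closed orbits. Then the conclusions of the Main Theorem hold for families of $K$-equivariant sections of $E$.
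\end{theorem}

\begin{proof}
Let $Z'=Z$ if (4) is required, and $Z'=\varnothing$ otherwise. Then the sections $f_p$ are holomorphic on a fixed $K$-invariant neighbourhood $O$ of $A\cup Z'$. Choose a smooth $K$-invariant strictly plurisubharmonic exhaustion $\rho$ that is negative on $A$ and positive outside $O$, and let $R$ be its Kempf--Ness set. Replace $A$ by the full convex set $\{\rho\leq0\}$.

By Lemma \ref{l:saturate}, after shrinking $O$, the family $f\vert P\times O$ extends to a $G$-equivariant holomorphic family $\tilde f$ on $P\times GO$. Since $\pi\vert R$ is proper, $\pi(A)\cup\pi(Z')$ has a Stein neighbourhood $U$ with $X_U\subset GO$ and $R_U\subset O$. Then $\tilde f=f$ on $P\times R_U$ and on $\Sigma\cap(P\times X_U)$.

Take a proper holomorphic map $\theta:U\to\C^N$ \cite{Narasimhan1960}. Then
\[ \Gamma=\{(x,\theta(\pi(x))):x\in X_U\} \]
is an invariant subvariety of $X\times\C^N$. We apply Theorem \ref{t:interpolation} to $X\times\C^N$ and the subvariety $\Gamma\cup(Z\times\C^N)$. The data are $\tilde f(p,x)$ on $P\times\Gamma$, and $f(p,x)$ on $\Sigma\times\C^N$ and on $P\times R\times\C^N$. They are compatible, and they are holomorphic on the union of the two subvarieties because near $\Gamma$ they are given by $\tilde f$. We obtain a holomorphic family $F$ on $P\times X\times\C^N$ with these values on $P\times\Gamma$ and $\Sigma\times\C^N$. We also obtain a homotopy $\Phi^t$ from $f$ to $F$ on $P\times R\times\C^N$ that is constant on both sets.

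Let $\theta_0:Q\to\C^N$ be continuous and equal to $\theta$ on a neighbourhood $U_0$ of $\pi(A)\cup\pi(Z')$. Put
\[ f'(p,x)=F(p,x,\theta_0(\pi(x))). \]
This is a continuous family of $G$-equivariant sections. It equals $f$ on $\Sigma'=\Sigma\cup(P\times O_0)$, where $O_0\subset O\cap X_{U_0}$ is a closed $K$-invariant neighbourhood of $A\cup Z'$. The homotopy $\Phi^t(p,x,\theta_0(\pi(x)))$ joins $f$ to $f'$ on $P\times R$ and is constant on $\Sigma'$.

We now pass from $R$ to $X$. Apply Lemma \ref{l:homotopy}(1) to the closed set
\[ (P\times X\times\{0,1\})\cup\big((\Sigma'\cup(P\times R))\times[0,1]\big). \]
This gives a $K$-invariant neighbourhood $N'$ of $R$ and a homotopy $\psi^t$ from $f$ to $f'$ on $P\times N'$ that is constant on $\Sigma'$. Take $g_t$ from Lemma \ref{l:push} for $N'$, and for a section $a$ put
\[ (S_ta)(p,x)=g_t(x)^{-1}a(p,g_t(x)x). \]
This is again a $K$-equivariant section, and $S_tf'=f'$. So $S_tf$, followed by $S_1\psi^t$, is a homotopy from $f$ to $f'$ on $P\times X$. It is constant at every point $(p,x)$ whose path $t\mapsto(p,g_t(x)x)$ lies in $\Sigma'$. Paths that start in $\Sigma$, in $P\times Z'$, or in $P\times A$ remain there, the last because $\rho$ does not exceed its initial value. The homotopy is therefore constant on $\Sigma$ and on $P\times O_1$, for a neighbourhood $O_1$ of $A\cup Z'$.

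Finally, let $\mathscr I$ be the ideal sheaf of $\pi(Z')$. By Theorem B and the Oka--Weil theorem for $\mathscr I^{\ell+1}$, there is a holomorphic map $\theta_1:Q\to\C^N$ such that the components of $\theta_1-\theta$ are sections of $\mathscr I^{\ell+1}$ on $U$ and are as small as we wish on $\pi(A)$. The homotopy
\[ F\big(p,x,((1-t)\theta_0+t\theta_1)(\pi(x))\big) \]
joins $f'$ to a holomorphic family on $P\times X$. It is constant on $\Sigma$, holomorphic over $U_0$, and within $\epsilon$ of $f$ on $P\times A$, and it agrees with $f$ to order $\ell$ along $Z'$. The two homotopies together satisfy (1)--(4).
\end{proof}

\section{Equivalent forms of the equivariant Oka property}  \label{s:consequences}

\noindent
As in \cite{KLS2021}, the cases of the conclusion of the Main Theorem in which $P$ is a point and $P_0$ is empty, required for all Stein $G$-manifolds $X$, are called $G$-BOPA (with $Z$ empty), $G$-BOPI (with $A$ empty and without (4)), and $G$-BOPAJI. We call the full conclusion, for all Stein $G$-spaces, $G$-POPAJI. We first show that the hypothesis of the Main Theorem cannot be weakened.

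\begin{corollary} \label{c:sharp}
Let $\mathscr H$ be a conjugation-invariant set of reductive closed subgroups of $G$, and let $Y$ be a $G$-manifold. The conclusion of the Main Theorem holds for all Stein $G$-spaces whose closed orbits have stabilisers in $\mathscr H$ if and only if $Y^H$ is Oka for all $H\in\mathscr H$.
\end{corollary}

\begin{proof}
Only necessity remains to be shown. For a Stein manifold $T$, the $G$-maps $G/H\times T\to Y$ correspond to the maps $T\to Y^H$. If $B\subset\C^n$ is compact and geometrically convex, then the hull of $(KH/H)\times B$ in $G/H\times\C^n$ lies in $G/H\times B$. Approximation on this hull shows that $Y^H$ has the convex approximation property.
\end{proof}

A $G$-manifold $Y$ is \emph{$G$-Runge} \cite{KLS2021} if, for each $G$-saturated Runge domain $\Omega$ in a Stein $G$-manifold $X$, the closure of the image of $\O^G(X,Y)$ in $\O^G(\Omega,Y)$ is a union of path components.

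It satisfies \emph{$G$-$\mathrm{Ell}_1$} \cite{Kusakabe2020b} if every holomorphic $G$-map $f$ from a Stein $G$-manifold $X$ to $Y$ has a dominating $G$-spray. This is a holomorphic $G$-map from a $G$-vector bundle over $X$ to $Y$ that equals $f$ on the zero section and is fibrewise submersive there. If the identity map of $Y$ has such a spray, then $Y$ is \emph{$G$-elliptic}.

\begin{corollary} \label{c:equivalence}
For a reductive complex Lie group $G$ and a $G$-manifold $Y$, the following are equivalent: the $G$-Oka property, $G$-BOPA, $G$-BOPI, $G$-BOPAJI, $G$-POPAJI, the $G$-Runge property, and $G$-$\mathrm{Ell}_1$.
\end{corollary}

\begin{proof}
Each of these properties implies that $Y$ is $G$-Oka. For the approximation properties, see the previous proof. For $G$-BOPI, the sources $G/H\times T$ show that $Y^H$ has the Oka property with interpolation, so it is Oka \cite{Larusson2005}. For the last two properties, see \cite[Proposition 6.3]{KLS2021} and \cite[Theorem A.3]{Kusakabe2020b}. Conversely, if $Y$ is $G$-Oka, then the Main Theorem gives all but the last two.

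For the $G$-Runge property, let $f^t$ be a path in $\O^G(\Omega,Y)$ such that $f^0$ is a limit of global holomorphic $G$-maps. Let $A\subset\Omega$ be compact and convex in $X$; such sets exhaust $\Omega$. Let $A'\subset\Omega$ be an invariant compact neighbourhood of $A$. By Lemma \ref{l:homotopy}(2), a global $G$-map sufficiently close to $f^0$ on $A'$ is homotopic there to $f^0$, and hence to $f^1$. By Lemma \ref{l:homotopy}(1), $f^1\vert A'$ extends to a continuous $K$-map on $X$. The Main Theorem then approximates $f^1$ on $A$ by global holomorphic $G$-maps.

For $G$-$\mathrm{Ell}_1$, let $f:X\to Y$ be as in the definition. Its graph has a $K$-invariant Stein neighbourhood $W$ in $X\times Y$. The vertical tangent bundle of $W\to X$ has a holomorphic connection by Theorem B, and we make it $K$-invariant by averaging. It induces an affine connection on each fibre of $W\to X$. The exponential maps of these connections define a holomorphic $K$-map $s$ from a neighbourhood of the zero section of $f^*TY$ to $Y$, with $s(0_x)=f(x)$ and with fibre derivative the identity at $0_x$.

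Precomposing $s$ with the radial retraction onto a thin $K$-invariant disc bundle gives a continuous $K$-map on the Stein $G$-manifold $f^*TY$. Apply the Main Theorem with $Z$ the zero section and $\ell=1$. The resulting holomorphic $G$-map is a dominating spray.
\end{proof}

Since $G$-elliptic manifolds are $G$-Oka \cite[Proposition 3.2]{KLS2021}, we obtain the following result by applying $G$-$\mathrm{Ell}_1$ to the identity map. It was previously known when the stabilisers are finite.

\begin{corollary} \label{c:elliptic}
A Stein $G$-manifold is $G$-elliptic if and only if it is $G$-Oka.
\end{corollary}

\begin{example}
The Koras--Russell cubic $\{x+x^2y+s^2+t^3=0\}\subset\C^4$ carries the action of $\C^*$ with weights $(6,-6,3,2)$. In \cite[Remark 1.2(e)]{KLS2025}, it is shown to be $\C^*$-Oka, and its $\C^*$-ellipticity is posed as an open question. By Corollary \ref{c:elliptic}, it is $\C^*$-elliptic.
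\end{example}

The next result answers the question raised for Danielewski manifolds at the end of \cite[Section 3]{KLS2025}.

\begin{corollary}
Let $G=(\C^*)^k$. A Stein $G$-manifold $Y$ that is $F$-elliptic for every finite subgroup $F$ of $G$ is $G$-elliptic.
\end{corollary}

\begin{proof}
Let $H$ be a reductive closed subgroup of $G$, and let $y\in Y^H$. The torsion elements are Zariski dense in $H$, so $(T_yY)^F=(T_yY)^H$ for some finite subgroup $F$ of $H$. The components of $Y^H$ and $Y^F$ through $y$ then coincide. Since $Y^F$ is Oka, it follows that $Y$ is $G$-Oka, and Corollary \ref{c:elliptic} applies.
\end{proof}

The Stein hypothesis in Corollary \ref{c:elliptic} cannot be dropped, so the Main Theorem covers targets that are outside the scope of \cite{KLS2025}.

\begin{example} \label{e:nonelliptic}
Let $C=\{0\}\cup\{1/j:j\geq1\}$ and $Y=\C^3\setminus(C\times C\times\{0\})$, with $\C^*$ acting on the last coordinate by multiplication. The fixed-point manifolds are $Y$ and $\C^2\setminus(C\times C)$. Both are complements of polynomially convex compact sets in dimension at least $2$, so they are Oka \cite{Kusakabe2024}. Thus $Y$ is $\C^*$-Oka. It is not elliptic, even without the action \cite[Corollary 1.4]{Kusakabe2020a}.
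\end{example}

\begin{remark}
The Main Theorem fails if only $K$ acts on the target. Let the circle act by scalar multiplication on the complement $Y$ of the closed unit ball in $\C^2$. Then $Y$ is Oka \cite{Kusakabe2024}, and the other fixed-point sets are empty. There are continuous equivariant maps $\C^*\to Y$. There are no holomorphic ones, since such a map would have the form $z\mapsto zv$.
\end{remark}

\end{document}
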